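\documentclass{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{enumerate}

\swapnumbers
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\id}{id}
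\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A non-linear Maslov index over non-uniruled manifolds]
{A non-linear Maslov index on prequantizations of non-uniruled manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent
Givental's non-linear Maslov index, and its extension to lens spaces, detect intersections of contact isotopies with the discriminant. We construct a subadditive index of this kind on every prequantization bundle over a closed symplectic manifold that is not uniruled. No assumption is made on the first Chern class, on the second homotopy group or on the divisibility of the Euler class. It follows that these contact manifolds are orderable, that their discriminant and oscillation metrics are unbounded, and that contactomorphisms isotopic to the identity have translated points for every contact form. We also obtain orderability and translated points for the link of any normal isolated singularity with a non-uniruled exceptional divisor.
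\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $V$ be a closed connected co-oriented contact manifold of dimension at least three, with contact form $\alpha$ and Reeb flow $\varphi^\alpha_s$. A point $p$ is a \emph{discriminant point} of a contactomorphism $\phi$ if $\phi(p)=p$ and $(\phi^*\alpha)_p=\alpha_p$. This condition does not depend on $\alpha$, and the contactomorphisms having such a point form the \emph{discriminant}. A discriminant point of $\varphi^\alpha_{-s}\circ\phi$ is called a \emph{translated point} of $\phi$ with \emph{time-shift} $s$ \cite{Sandon}.

We write $G=\Cont_0(V)$ for the identity component of the contactomorphism group and $\wt G$ for its universal cover. The class of $\{\varphi^\alpha_{st}\}_{t\in[0,1]}$ in $\wt G$ is again denoted by $\varphi^\alpha_s$, and an element of $\wt G$ is said to lie on the discriminant if its image in $G$ does. An element is \emph{positive}, \emph{non-negative} or \emph{non-positive} if it is generated by a contact Hamiltonian with that sign, and $\phi\le\psi$ means that $\psi\phi^{-1}$ is non-negative. Following Eliashberg and Polterovich \cite{EP}, $V$ is \emph{orderable} if $\le$ is a partial order. Equivalently, the identity of $\wt G$ is not positive.

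For real projective space Givental \cite{Givental} defined an integer-valued function on $\wt G$ that can only jump on the discriminant. Granja, Karshon, Pabiniak and Sandon \cite{GKPS} extended this \emph{non-linear Maslov index} to lens spaces. From it they derived orderability, unboundedness of the metrics of Colin and Sandon \cite{CS}, and existence of translated points. They presented this as a first step towards other \emph{prequantizations}, that is, principal $\R/\Z$-bundles $V\to M$ with a connection form $\alpha_0$ such that $d\alpha_0$ is the pullback of a symplectic form $\omega_M$ on the closed connected manifold $M$.

Some hypothesis on the bundle is needed. The standard sphere is a prequantization of complex projective space, but it is not orderable \cite{EKP}, and it has contactomorphisms without translated points \cite{Cant}. Hedicke and Shelukhin \cite{HS} obtained more non-orderable prequantizations from subcritical polarizations. In the present article we show that such behaviour can only occur when the base is covered by holomorphic spheres.

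We call $(M,\omega_M)$ \emph{uniruled} if, for every compatible almost complex structure $J_M$, every point of $M$ lies on a non-constant $J_M$-holomorphic sphere. The following manifolds are not uniruled (see Section \ref{sec: applications}):
\begin{itemize}
\item projective manifolds that are not covered by rational curves, in particular those of non-negative Kodaira dimension, with any K\"ahler form;
\item symplectic four-manifolds that are neither rational nor ruled, minimal or not;
\item symplectic manifolds with $c_1=-\tau[\omega_M]$ for some $\tau\ge0$.
\end{itemize}

On a prequantization the Reeb flow of $\alpha_0$ has period one. We denote by $R=\varphi^{\alpha_0}_1\in\wt G$ the class of this loop. The main result is the following.

\begin{thm}\label{thm: main}
Let $V$ be a prequantization of a closed symplectic manifold that is not uniruled. There is a map
$$
\mu\colon\wt{\Cont}_0(V)\to\Z
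$$
with $\mu(R^l)=l$ for all $l\in\Z$ that has the following properties.
\begin{enumerate}[\upshape(i)]
\item \emph{(Triangle inequality and invariance.)} For all $\phi$ and $\psi$,
$$
\mu(\phi\psi)\le\mu(\phi)+\mu(\psi)\qquad\text{and}\qquad\mu(\psi\phi\psi^{-1})=\mu(\phi)\,.
$$
\item \emph{(Positivity.)} If $\phi\le\psi$ then $\mu(\phi)\le\mu(\psi)$. If $\phi$ is positive then $\mu(\phi)>0$.
\item \emph{(Relation with discriminant points.)} The map $\mu$ is constant along every smooth path that avoids the discriminant.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor: main}
Let $V$ be a prequantization of a closed symplectic manifold that is not uniruled. Then:
\begin{enumerate}[\upshape(i)]
\item $V$ is orderable.
\item The discriminant and oscillation metrics on $\wt{\Cont}_0(V)$ are unbounded.
\item Every $\phi\in\Cont_0(V)$ has a translated point with respect to every contact form, and the set of its time-shifts is unbounded above and below.
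\end{enumerate}
\end{cor}

Earlier results on prequantizations rest on asphericity, on an index condition or on a special presentation of the base. If $\omega_M$ vanishes on $\pi_2(M)$ then $V$ is hypertight, and orderability and translated points are given by \cite{AFM,MN}. For such bases and non-primitive Euler class, Cant, Kilgore and Zhang \cite{CKZ} constructed an index with property (iii) by equivariant Floer theory. Certain monotone toric bases are treated in \cite{BZ,GKPS,Tervil}.

The closest work is that of Bae, Kang and Kim \cite{BKK}, which follows \cite{AK} and an announcement by Albers, Shelukhin and Zapolsky. They assume that every $A\in\pi_2(M)$ of positive area has $c_1(A)\ge2$ or $c_1(A)\le2-\frac12\dim M$. Under this assumption they relate the Rabinowitz Floer homology of $V$ to quantum multiplication by the Euler class, and deduce orderability and existence of translated points when that class is not primitive. Their assumption fails, for instance, for every non-minimal four-manifold and for every Calabi--Yau threefold that contains a rational curve. In Theorem \ref{thm: main} the base may contain holomorphic spheres of any Chern number, and the Euler class is arbitrary.

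The proof uses only the disc bundle that fills $V$ and its zero section. It applies to any strong filling that contains a \emph{non-uniruled divisor} in the sense of Definition \ref{def: divisor}. In this generality there is no periodic Reeb flow, and the index is replaced by a real-valued selector.

\begin{thm}\label{thm: selectors}
Suppose that $V$ has a strong symplectic filling that contains a non-uniruled divisor. Then $V$ is orderable, and for every contact form $\alpha$ there is a map $c_\alpha\colon\wt{\Cont}_0(V)\to\R$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $c_\alpha(\id)=0$ and $c_\alpha(\varphi^\alpha_s\phi)=s+c_\alpha(\phi)$.
\item $c_\alpha(\phi\psi)\le c_\alpha(\phi)+c_\alpha(\psi)$ and $c_\alpha(\psi\phi\psi^{-1})=c_{\psi^*\alpha}(\phi)$.
\item If $\phi\le\psi$ then $c_\alpha(\phi)\le c_\alpha(\psi)$.
\item $c_\alpha(\phi)$ is the time-shift of a translated point of $\phi$ with respect to $\alpha$.
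\end{enumerate}
\end{thm}

\begin{cor}\label{cor: links}
The conclusions of Theorem \ref{thm: selectors} hold for:
\begin{enumerate}[\upshape(i)]
\item prequantizations of closed symplectic manifolds that are not uniruled;
\item links of normal isolated singularities that have a resolution with a non-uniruled exceptional divisor;
\item the connected convex end of any Liouville cobordism whose concave end is as in \textup{(i)} or \textup{(ii)}.
\end{enumerate}
\end{cor}

\begin{rmk}
The indices of \cite{Givental,GKPS} are quasimorphisms, whereas for $\mu$ we prove only the triangle inequality. We also do not decide which uniruled bases have orderable prequantizations. The sphere and real projective space show that both answers occur.
\end{rmk}

The idea of the proof is as follows. A positive contractible loop gives a Hamiltonian connection on $\wh W\times S^2\to S^2$, where $\wh W$ is the completed filling. The connection is trivial on the compact part, and its curvature confines holomorphic sections to a bounded set. The sections homologous to $\{\mathrm{pt}\}\times S^2$ then form a compact moduli space, whose evaluation map has degree zero. We would like to get a contradiction by showing that only the constant section passes through a point $x$ of the divisor. No bubble passes through $x$, by hypothesis. However, a non-constant section may cross the divisor at $x$, compensating for this intersection by bubbles elsewhere. To rule this out we give the divisor an orbifold structure of very large order $k$. A section that crosses it without a bubble at the crossing must then do so with multiplicity at least $k$, and this costs too much energy. The degree is therefore $\pm1$.

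Several ingredients come from other work. The use of root orbifolds to impose tangency conditions is due to Cadman \cite{Cadman}, see also \cite{ACW}. That spheres in a divisor can propagate to the ambient manifold is the theme of Li and Ruan \cite{LR}. Curvature estimates on punctured spheres were used by Entov \cite{Entov} to study products of conjugacy classes, and positive loops were studied with holomorphic curves in \cite{AFM,CHK}. The slow deformations of Section \ref{sec: connections} are familiar from contact Floer homology \cite{UZ}. Our selectors are modelled on the order selectors of Allais and Arlove \cite{AA}, which are not spectral a priori. The only virtual technique that we need is the existence of the Kuranishi structure of Chen and Ruan \cite{CR}, recalled in Theorem \ref{thm: CR}.

In Section \ref{sec: connections} we introduce a class of Hamiltonian connections and prove that their holomorphic sections are confined. In Section \ref{sec: roots} we carry out the degree argument. Section \ref{sec: index} contains the definitions of $c_\alpha$ and $\mu$ and the proof of their properties. The two corollaries are proved in Section \ref{sec: applications}.

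\section{Hamiltonian connections}\label{sec: connections}

Let $(W,\omega)$ be a connected strong symplectic filling of $V$. Let $\wh W=W\cup([1,\infty)\times V)$ be its completion, with $\omega=d(r\alpha)$ on the end, and set $r=1$ on $W$. We fix a compatible almost complex structure $J$ on $\wh W$ that is \emph{cylindrical}, i.e.\ invariant on the end under the dilations $(r,p)\mapsto(cr,p)$. Such a dilation multiplies the metric $g=\omega(\cdot,J\cdot)$ by $c$.

\subsection*{Conical connections}

A function on the symplectization $(0,\infty)\times V$ is \emph{conical} if it has the form $H=rh$ with $h\in C^\infty(V)$. We use the convention $\iota_{X_H}\omega=-dH$. The flow of $rh_t$ is then the lift of the contact isotopy generated by $h_t$. The fixed points of the lift of a contactomorphism are exactly the points that lie over its discriminant points. Fix a smooth function $\chi(r)$ equal to $0$ for $r\le2$ and to $1$ for $r\ge3$. For conical $H$ we regard $\wh H=\chi(r)H$ as a function on $\wh W$.

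A \emph{connection} on an oriented surface $\Sigma$ is a $1$-form $\bH$ on $\Sigma$ with values in conical functions. If $\bH=P\,ds+Q\,dt$ in oriented coordinates, its curvature is
$$
\calK(\bH)=\big(\del_sQ-\del_tP+\omega(X_P,X_Q)\big)\,ds\wedge dt\,.
$$
The same formula defines $\calK(\wh\bH)$ on $\wh W$. It vanishes on $W$ and equals $\calK(\bH)$ on $\{r\ge3\}$.

The restriction of $\bH$ to a path in $\Sigma$ is a time-dependent conical Hamiltonian. It thus defines an element of $\wt G$, the \emph{holonomy} along the path. A connection is flat if and only if it has locally the form $df\cdot f^{-1}$ for a smooth map $f$ to $G$. We will use the following consequence.

\begin{lemma}\label{lem: flat}
A flat connection defined near the boundary of a disc extends to a flat connection on the disc if its holonomy along the boundary is the identity of $\wt G$.
\end{lemma}

\begin{proof}
The connection is $df\cdot f^{-1}$ for a smooth map $f$ from a collar to $G$. This map is null-homotopic, so after shrinking the collar it extends smoothly to the disc.
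\end{proof}

\begin{defi}\label{def: tame}
A \emph{neck} of a connection $\bH$ on $\Sigma$ is an embedded annulus $[0,L]\times\R/\Z\subset\Sigma$, with oriented coordinates $(s,t)$, on which $\bH=H_{s,t}\,dt$ and which has the following property. There is a constant $C$ such that, for all $s$ and all smooth loops $\gamma\colon\R/\Z\to\wh W$,
\begin{equation}\label{eq: neck}
\int_0^1(\del_s\wh H_{s,t})(\gamma(t))\,dt\le\frac12\int_0^1\big|\dot\gamma-X_{\wh H_{s,t}}(\gamma)\big|^2dt+C\,.
\end{equation}
A connection on a compact surface is \emph{tame} if it has finitely many disjoint necks outside of which $\calK(\bH)\le0$.
\end{defi}

Paths that avoid the discriminant give rise to necks, provided that they are traversed slowly.

\begin{lemma}\label{lem: neck}
Let $H_{s,t}$, for $s\in[0,1]$ and $t\in\R/\Z$, be a smooth family of conical functions. Assume that for every $s$ the time-one map of $H_{s,\cdot}$ has no discriminant points. Then, for $L$ large enough, $H_{s/L,t}\,dt$ makes $[0,L]\times\R/\Z$ a neck.
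\end{lemma}

\begin{proof}
We first find constants $\delta>0$ and $C_1$ such that, for all $s\in[0,1]$ and all loops $\gamma$,
\begin{equation}\label{eq: loops}
\int_0^1\big|\dot\gamma-X_{\wh H_{s,t}}(\gamma)\big|^2dt\ge\delta\,\max_t r(\gamma(t))-C_1\,.
\end{equation}
For $t_0\in[0,1]$ and $t\in[t_0,t_0+1]$ let $\Phi_t$ be the flow of $\wh H_{s,\cdot}$ from time $t_0$ to time $t$. Outside a compact set these maps commute with dilations. Hence the maps $\Phi_t^{-1}$ have a common Lipschitz constant $\Lambda$, independent of $s$, $t_0$ and $t$. Outside a compact set, $\Phi_{t_0+1}$ is the lift of a conjugate of the time-one map, and this lift has no fixed points. By compactness of $V$ and of the parameter space, and by the scaling of $g$, there is $\delta_1>0$ such that
$$
\dist\big(q,\Phi_{t_0+1}^{-1}(q)\big)\ge\delta_1\sqrt{r(q)}
$$
whenever $r(q)$ is large enough.

Given $\gamma$, choose $t_0$ so that $r\circ\gamma$ is maximal at $t_0$, and put $q=\gamma(t_0)$. The path $t\mapsto\Phi_t^{-1}(\gamma(t))$ joins $q$ to $\Phi_{t_0+1}^{-1}(q)$, and its speed is at most $\Lambda\,|\dot\gamma-X_{\wh H_{s,t}}|$. By the Cauchy--Schwarz inequality, the left hand side of \eqref{eq: loops} is at least $(\delta_1/\Lambda)^2\,r(q)$ when $r(q)$ is large. This proves \eqref{eq: loops}.

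There is a constant $C_2$ with $|\del_s\wh H_{s,t}|\le C_2r$. For the rescaled family, the left hand side of \eqref{eq: neck} is therefore at most $(C_2/L)\max_t r(\gamma(t))$. So \eqref{eq: neck} follows from \eqref{eq: loops} as soon as $L\ge2C_2/\delta$.
\end{proof}

A \emph{tame disc} is a closed disc with a tame connection that equals $H_t\,dt$ in a boundary collar $[0,1]\times\R/\Z$, where $s$ increases towards the boundary. Its \emph{holonomy} is the element of $\wt G$ generated by $H_t$. Let $\calT\subset\wt G$ be the set of holonomies of tame discs.

\begin{prop}\label{prop: T}
The set $\calT$ has the following properties.
\begin{enumerate}[\upshape(N1)]
\item It contains all non-positive elements.
\item It is closed under products and under conjugation by elements of $\wt G$.
\item If it contains one point of a smooth path that avoids the discriminant, then it contains the whole path.
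\end{enumerate}
Moreover, if $\calT$ contains a positive element then there is a tame connection on $S^2$ whose curvature is strictly negative over some closed disc $U$ disjoint from the necks.
\end{prop}

\begin{proof}
(N1) After reparametrizing time, a non-positive element is generated by a periodic Hamiltonian $H_t\le0$. Let $\beta\colon[0,1]\to[0,1]$ be non-decreasing, equal to $0$ near $0$ and to $1$ near $1$. Put the connection $\beta(s)H_t\,dt$ on a collar of the disc and extend it by zero. Its curvature is $\beta'(s)H_t\,ds\wedge dt\le0$.

(N2) Take tame discs with holonomies $\phi_1$ and $\phi_2$, and elements $\psi_1,\psi_2\in\wt G$. Let $H_t$ be any periodic conical Hamiltonian that generates $(\psi_1\phi_1\psi_1^{-1})(\psi_2\phi_2\psi_2^{-1})$. Embed the two discs disjointly in the interior of a third one, and put $H_t\,dt$ near the boundary of the latter. Join the base points of the inner boundary circles to that of the outer circle by arcs with disjoint interiors. Extend the connection flatly to a neighbourhood of these arcs, so that their holonomies are $\psi_1$ and $\psi_2$. The remaining region is a disc. If the arcs are placed in the appropriate order, the holonomy along its boundary is trivial, so Lemma \ref{lem: flat} applies. The result is a tame disc, which proves (N2). Taking the zero connection on the second disc, we also see that any periodic Hamiltonian that generates an element of $\calT$ occurs at the boundary of a tame disc.

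(N3) Reparametrize the path $\{\phi_s\}$ so that it is constant near its ends. Choose a smooth family of periodic Hamiltonians $H_{s,t}$ generating $\phi_s$, independent of $s$ near the ends. If $\phi_0\in\calT$ then there is a tame disc with boundary Hamiltonian $H_{0,t}$. Attaching the neck of Lemma \ref{lem: neck} to its boundary shows that $\phi_1\in\calT$. The same argument applies to every subpath, in either direction.

Finally, let $\phi\in\calT$ be positive. In the construction of (N1) for $\phi^{-1}$ we can take $H_t<0$ for $t$ in an interval. The curvature is then strictly negative over some closed disc $U$. Apply the construction of (N2) to $\phi$ and $\phi^{-1}$, with outer Hamiltonian zero, and close up the surface by a disc with the zero connection.
\end{proof}

\subsection*{Confinement of holomorphic sections}

Fix a connection $\bH$ on $S^2$ as in the last statement of Proposition \ref{prop: T}. Choose a complex structure $j$ on $S^2$, compatible with the orientation, for which $s+it$ is holomorphic on each neck. Choose also an area form $\sigma$. The \emph{horizontal planes} of $\wh W\times S^2$ consist of the vectors $(X_{\wh\bH(\zeta)},\zeta)$ with $\zeta\in TS^2$. Let $\wt J$ be the almost complex structure that is $J$ on the fibres and the lift of $j$ on the horizontal planes. The projection to $S^2$ is holomorphic, and $\wt J$ is the product structure on $W\times S^2$.

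The graph of a map $u\colon S^2\to\wh W$ is $\wt J$-holomorphic if and only if
$$
\del_su-X_{\wh P}+J\big(\del_tu-X_{\wh Q}\big)=0
$$
in holomorphic coordinates $s+it$, where $\bH=P\,ds+Q\,dt$. Put $e(u)=|\del_su-X_{\wh P}|^2ds\wedge dt$ and $E(u)=\int_{S^2}e(u)$. Expanding $\omega(\del_su-X_{\wh P},\del_tu-X_{\wh Q})$ gives
$$
e(u)=u^*\omega-d\big(\wh\bH(u)\big)+\calK(\wh\bH)(u)\,,
$$
and hence the usual energy identity (cf.\ \cite[Chapter 8]{MS})
\begin{equation}\label{eq: energy}
E(u)=\int_{S^2}u^*\omega+\int_{S^2}\calK(\wh\bH)(u)\,.
\end{equation}

A \emph{null section} is a connected $\wt J$-holomorphic curve of total $\omega$-area zero that consists of the graph of a map $u$ and of finitely many spheres contained in fibres. We call these spheres \emph{bubbles}, and $u$ the \emph{principal component}.

\begin{prop}\label{prop: confinement}
There is a constant $C_0\ge3$ such that every null section is contained in $\{r\le C_0\}\times S^2$ and its principal component satisfies $E(u)\le C_0$.
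\end{prop}

\begin{proof}
The letter $C$ denotes various constants that do not depend on the curve. Let $B\ge0$ be the total area of the bubbles, so that $\int u^*\omega=-B$.

Outside the necks we have $\calK(\wh\bH)\le C\sigma$, because the curvature is non-positive on $\{r\ge3\}$ and $\{r\le3\}$ is compact. Over $U$ we have the stronger estimate $\calK(\wh\bH)\le(C-\delta r)\sigma$ for some $\delta>0$. On a neck, $e(u)=|\del_tu-X_{\wh H_{s,t}}|^2ds\wedge dt$ and $\calK(\wh\bH)=\del_s\wh H_{s,t}\,ds\wedge dt$. By \eqref{eq: neck}, the necks contribute at most $\frac12E(u)+C$ to the curvature integral. Thus \eqref{eq: energy} gives
$$
\frac12E(u)+B+\delta\int_Ur(u)\,\sigma\le C\,.
$$
So $E(u)$ and $B$ are bounded, and the curve meets $\{r\le C\}\times S^2$.

On $\{r\ge3\}\times S^2$ the structure $\wt J$ is invariant under dilations. So is the Hermitian metric $g_0$ that is $g/r$ on the fibres, is given by $\sigma$ on the horizontal planes, and makes these two distributions orthogonal. The $g_0$-area of the part of the curve in this region is at most $E(u)+\int_{S^2}\sigma+B$, and so it is bounded.

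Since $\wt J$ and $g_0$ are dilation invariant and $V\times S^2$ is compact, the monotonicity lemma \cite{Sikorav} holds with uniform constants on $\{r\ge4\}\times S^2$. That is, there are $\epsilon,a>0$ such that a closed connected holomorphic curve that passes through the centre of an $\epsilon$-ball, and is not contained in it, has area at least $a$ in that ball. A connected curve that meets both $\{r\le C\}$ and $\{r=\rho\}$ passes through the centres of a number of disjoint such balls that tends to infinity with $\rho$. Hence $\rho$ is bounded.
\end{proof}

\section{Root orbifolds}\label{sec: roots}

In this section we prove that $\calT$ contains no positive element if the filling contains a non-uniruled divisor.

\subsection*{Non-uniruled divisors}

Let $D$ be a compact $J$-complex submanifold of real codimension two in the interior of $W$. A \emph{$k$-th root} of $\wh W$ along $D$ is a symplectic orbifold $(\wh W_k,\omega_k)$, with a compatible almost complex structure $J_k$ and a holomorphic map $p_k\colon\wh W_k\to\wh W$, such that:
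\begin{itemize}
\item $p_k$ is a homeomorphism, is a diffeomorphism over $\wh W\smallsetminus D$, and is symplectic over a neighbourhood of $\{r\ge1\}\smallsetminus\operatorname{int}W$;
\item near each point of $D$, in suitable smooth charts in which $D=\{w=0\}$, it is the map $(\C/\Z_k)\times\C^{n-1}\to\C\times\C^{n-1}$, $(w,v)\mapsto(w^k,v)$.
\end{itemize}

\begin{defi}\label{def: divisor}
We say that $D$ is a \emph{non-uniruled divisor} of the filling $W$ if the cylindrical structure $J$, for which $D$ is complex, can be chosen so that:
\begin{enumerate}[(a)]
\item some point $x\in D$ lies on no non-constant $J$-holomorphic sphere in $\wh W$;
\item $\wh W$ has a $k$-th root along $D$ for every $k$.
\end{enumerate}
\end{defi}

Condition (b) only asks that $J$ be of a standard form near $D$, as the next two examples show.

\begin{ex}\label{ex: bundle}
Let $\pi\colon V\to M$ be a prequantization and $J_M$ a compatible almost complex structure on $M$. For $k\ge1$ let $\wh W_k$ be the quotient of $V\times\C$ by the circle action
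$$
t\cdot(p,w)=\big(\varphi^{\alpha_0}_{kt}(p),e^{-2\pi it}w\big)\,,
$$
and let $p_k[p,w]=[p,w^k]$. Then $\wh W=\wh W_1$ is a Hermitian line bundle over $M$. Let $D$ be its zero section and $\varrho=\pi|w|^2$. The complement of $D$ is $(0,\infty)\times V$, and the form $\omega=d\big((1+\varrho)\alpha_0\big)$ extends over $D$ to a symplectic form. Thus $\wh W$ is the completion of the strong filling $W=\{\varrho\le1\}$.

Let $J$ be the lift of $J_M$ on $\ker\alpha_0$, and let it map $b(\varrho)\del_\varrho$ to the Reeb vector field. Here $b>0$, with $b=4\pi\varrho$ near $0$ and $b=1+\varrho$ for $\varrho\ge\frac12$. Near $D$ this is the linear almost complex structure determined by $J_M$ and the connection. Hence $J$ extends over $D$, and it lifts to a smooth $J_k$ on $\wh W_k$, given in local charts by the connection form divided by $k$.

Choose a function $f$ with $f'>0$ that is a small multiple of $\varrho^{1/k}$ near $0$ and equals $\varrho$ for $\varrho\ge\frac12$. Then $\omega_k=p_k^*\,d\big((1+f(\varrho))\alpha_0\big)$ extends to a symplectic form on $\wh W_k$ that is compatible with $J_k$. So (b) holds.

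The projection $\wh W\to M$ is holomorphic, and its fibres contain no non-constant spheres. Hence (a) holds as soon as some point of $M$ lies on no non-constant $J_M$-holomorphic sphere. We conclude that $D$ is a non-uniruled divisor if $M$ is not uniruled.
\end{ex}

\begin{ex}\label{ex: integrable}
Condition (b) also holds if $J$ is integrable near $D$. Local equations of $D$ define the complex orbifold $\wh W_k$. Let $\mathfrak s$ be the canonical section of $\mathcal O(D)$, choose a Hermitian metric, and let $\beta$ be a cut-off function equal to $1$ near $D$ and supported where $J$ is integrable. The function $\beta\,\|\mathfrak s\|^{2/k}$ is smooth on $\wh W_k$. The form $p_k^*\omega$ is positive off $D$. Along $D$ it is semi-positive, with kernel the $w$-direction, and $i\del\bar\del\|\mathfrak s\|^{2/k}$ is semi-positive and positive on this kernel. Therefore $\omega_k=p_k^*\omega+\epsilon\,i\del\bar\del(\beta\,\|\mathfrak s\|^{2/k})$ is symplectic and compatible with $J_k$ for small $\epsilon>0$.
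\end{ex}

\subsection*{Orbifold stable maps}

We consider orbifold stable maps of genus zero with one marked point, in the sense of \cite{CR}. We always take the marked point to be \emph{untwisted}, i.e.\ not an orbifold point of the domain. The domain is then a tree of spheres whose only orbifold points are at nodes. Near every smooth point of the domain the map lifts to a holomorphic map into a uniformizing chart. A component on which the underlying map is constant has at least three special points.

\begin{thm}[Chen and Ruan \cite{CR}]\label{thm: CR}
Let $Y$ be a closed symplectic orbifold with a compatible almost complex structure, and let $A\in H_2(Y;\Z)$. The space $\calM$ of orbifold stable maps of genus zero in the class $A$ with one untwisted marked point is compact and metrizable in the Gromov topology. It carries an oriented Kuranishi structure of dimension $\dim Y+2c_1(A)-4$, to which the evaluation map $\ev\colon\calM\to Y$ extends.
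\end{thm}

The charts are those of Fukaya and Ono \cite{FO}. In particular, at a map with smooth domain whose linearized Cauchy--Riemann operator is surjective, the Kuranishi section is transverse to zero. We call such a map \emph{regular}. The theorem will be used only through the following consequence.

\begin{lemma}\label{lem: degree}
Suppose that $Y$ is connected and $c_1(A)=2$, and let $\calM'\subset\calM$ be open and closed. Assume that some smooth point $y\in Y$ has exactly one preimage in $\calM'$, that this map is regular and has no automorphisms, and that $\ev$ is a local diffeomorphism there. Then $\ev(\calM')=Y$.
\end{lemma}

\begin{proof}
The compact space $\calM'$ inherits an oriented Kuranishi structure of dimension $\dim Y$. By \cite[Section 6]{FO}, the zero set of a small transverse multisection defines a rational cycle in $Y$, of class $m[Y]$ for some $m\in\Q$. This cycle lies in an arbitrarily small neighbourhood of $\ev(\calM')$. Hence $m=0$ if $\ev(\calM')\ne Y$.

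On the other hand, $m$ is the degree of the cycle at $y$. If the perturbation is small, only a neighbourhood of the given map contributes to this degree. In its chart, the Kuranishi section and $\ev$ together form a local diffeomorphism onto an open subset of the product of the obstruction space with $Y$. Each branch of the multisection therefore has the same local degree $\pm1$, and so $m=\pm1$.
\end{proof}

\subsection*{The degree argument}

\begin{thm}\label{thm: key}
Let $D$ be a non-uniruled divisor of $W$, and let $J$ and $x$ be as in Definition \ref{def: divisor}. Then $\calT$ contains no positive element.
\end{thm}

\begin{proof}
Suppose that it does. Let $\bH$ be the connection on $S^2$ given by Proposition \ref{prop: T}, and let $\wt J$ and $C_0$ be as in Proposition \ref{prop: confinement}.

\smallskip
\textit{Step 1: Choice of the order of the root.}
Let $\eta$ be a closed $2$-form supported in the interior of $W$ and Poincar\'e dual to $D$. Let $u$ be the principal component of a null section. Since $\wh\bH$ vanishes on $W$, the map $u$ is $J$-holomorphic on the preimage of the support of $\eta$. So $|u^*\eta|\le C\,e(u)$ for a constant $C$ that depends only on $\eta$ and $g$. It follows that
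$$
u\cdot D=\int_{S^2}u^*\eta\le CC_0\,.
$$
If $u$ is not contained in $D$ then, by positivity of intersections with the $J$-complex hypersurface $D$, all its intersections with $D$ are isolated and have positive index. Fix an integer $k>\max\{1,CC_0\}$. Then
\begin{equation}\label{eq: index}
\text{either $u(S^2)\subset D$, or every intersection of $u$ with $D$ has index less than $k$.}
\end{equation}

\smallskip
\textit{Step 2: A closed orbifold.}
Fix $\rho>C_0$. Every closed contact manifold has a symplectic cap \cite{EH,CE,Lazarev}. After rescaling the cap, we can therefore embed $\{r\le\rho+2\}\subset\wh W$ symplectically in a closed connected symplectic manifold $X$. For a prequantization one can simply take a symplectic cut. Extend $J$ to a compatible structure on $X$. Multiply $\wh\bH$ by a function of $r$ equal to $1$ for $r\le\rho$ and to $0$ for $r\ge\rho+1$. This gives a $1$-form $\bH'$ on $S^2$ with values in $C^\infty(X)$.

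Replace $W\subset X$ by $p_k^{-1}(W)$. We obtain a closed symplectic orbifold $(X_k,\omega_k)$, with a holomorphic map $p_k\colon X_k\to X$. Since $\bH'$ vanishes on $W$, it is also defined on $X_k$. It determines as before horizontal planes and an almost complex structure $\wt J_k$ on $Y=X_k\times S^2$.

Regard $\bH'$ as a $1$-form on $Y$ and put $\Omega=\omega_k-d\bH'+K\sigma$. The horizontal planes are $\Omega$-orthogonal to the fibres, and $\Omega$ restricts on them to $K\sigma-\calK(\bH')$. So, for $K$ large, $\Omega$ is symplectic and compatible with $\wt J_k$. Let $\calM$ be the moduli space of Theorem \ref{thm: CR} for the class $A=[\{\mathrm{pt}\}\times S^2]$, which has $c_1(A)=2$.

\smallskip
\textit{Step 3: An open and closed subset of $\calM$.}
Let $\calM'\subset\calM$ be the open subset formed by the stable maps with image in $\{r<\rho\}\times S^2$. Take an element of $\calM'$. Its projection to $S^2$ is holomorphic of degree one. So one component is a section, and the others lie in fibres.

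Compose the stable map with $p_k\times\id$. The components of the resulting curve in $\wh W\times S^2$ are continuous, of finite area, and $\wt J$-holomorphic away from the nodes. By removal of singularities they are $\wt J$-holomorphic spheres. Their total $\omega$-area is zero, because the curve represents $A$. Thus we obtain a null section.

By Proposition \ref{prop: confinement}, every element of $\calM'$ lies in $\{r\le C_0\}\times S^2$. Hence $\calM'$ is also closed in $\calM$, and
\begin{equation}\label{eq: not onto}
\ev(\calM')\ne Y\,.
\end{equation}

\smallskip
\textit{Step 4: Stable maps through the point $x$.}
Identify $x$ with its preimage in $X_k$, and fix $z_0\in S^2$. We claim that every element of $\calM'$ with $\ev=(x,z_0)$ has image $\{x\}\times S^2$.

Suppose first that the marked point is not on the principal component. It then lies on a tree of components in the fibre over $z_0$. This tree carries only the marked point and one node attaching it to the principal component. By stability, its components cannot all be constant. A non-constant component that is nearest in the tree to the marked point passes through $x$. Its composition with $p_k$ is a non-constant $J$-holomorphic sphere through $x$, contrary to our hypothesis.

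So the marked point is the point $z_0$ of the principal component, and this is not an orbifold point of the domain. Near $z_0$ the principal component therefore lifts to a holomorphic map $z\mapsto(w(z),v(z))$ into a uniformizing chart, with $w(z_0)=0$. Its image $u$ in $\wh W$ is given by $z\mapsto(w(z)^k,v(z))$. If $u$ is not contained in $D$ then $w$ has an isolated zero at $z_0$, of positive index by positivity of intersections in the chart. Then $u$ meets $D$ at $z_0$ with index at least $k$, which is excluded by \eqref{eq: index}.

Thus $u(S^2)\subset D$. As $\wh\bH$ vanishes on $W$, the map $u$ is a $J$-holomorphic sphere through $x$, and so it is constant. The bubbles now have total area zero, and so they are constant too. This proves the claim.

\smallskip
\textit{Step 5: Conclusion.}
By Step 4 and compactness of $\calM'$, every element of $\calM'$ whose evaluation is close enough to $(x,z_0)$ has image in $\operatorname{int}(W)\times S^2$. There $\wt J$ is the product structure. Since the total $\omega$-area is zero, the projection of such a curve to $W$ is constant.

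Choose $y\in W\smallsetminus D$ close to $x$. The only element of $\calM'$ with $\ev=(y,z_0)$ is then the constant section $\{y\}\times S^2$, marked at $z_0$. It has no automorphisms. It is regular, because its linearized operator is the standard Cauchy--Riemann operator on the sum of a trivial bundle and $TS^2$. The nearby elements of $\calM'$ are the nearby marked constant sections, so $\ev$ is a local diffeomorphism there. By Lemma \ref{lem: degree} we have $\ev(\calM')=Y$, which contradicts \eqref{eq: not onto}.
\end{proof}

\section{The non-linear Maslov index}\label{sec: index}

Let $\calN$ be the smallest subset of $\wt G$ with the properties (N1), (N2) and (N3) of Proposition \ref{prop: T}. It depends only on the contact manifold $V$. By (N1) and (N2),
\begin{equation}\label{eq: lower}
\phi\le\psi\ \text{ and }\ \psi\in\calN\quad\Longrightarrow\quad\phi=(\phi\psi^{-1})\psi\in\calN\,.
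\end{equation}
Throughout this section we assume that $V$ has a strong filling with a non-uniruled divisor. Since $\calN\subset\calT$, Theorem \ref{thm: key} gives
\begin{equation}\label{eq: no positive}
\text{$\calN$ contains no positive element.}
\end{equation}

\subsection*{Spectral selectors}

For a contact form $\alpha$ and $\phi\in\wt G$ consider the set
$$
I_\alpha(\phi)=\{\,s\in\R\mid\varphi^\alpha_{-s}\phi\in\calN\,\}\,.
$$
If $\phi$ is generated by $h_t$ then $\varphi^\alpha_{-s}\phi$ is generated by $-s+h_t\circ\varphi^\alpha_{st}$. This element is thus non-positive for large $s$ and positive for large $-s$. By (N1), \eqref{eq: lower} and \eqref{eq: no positive}, the set $I_\alpha(\phi)$ is a half-line that is bounded below. We define
$$
c_\alpha(\phi)=\inf I_\alpha(\phi)\,.
$$

\begin{proof}[Proof of Theorem \ref{thm: selectors}]
The identity belongs to $\calN$ by (N1). By \eqref{eq: no positive} it is not positive, so $V$ is orderable.

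By (N1) and \eqref{eq: no positive} we have $I_\alpha(\id)=[0,\infty)$, and clearly $I_\alpha(\varphi^\alpha_s\phi)=s+I_\alpha(\phi)$. This gives (i).

If $s\in I_\alpha(\phi)$ and $s'\in I_\alpha(\psi)$ then (N2) shows that
$$
\varphi^\alpha_{-s-s'}\,\phi\psi=\big(\varphi^\alpha_{-s'}(\varphi^\alpha_{-s}\phi)\varphi^\alpha_{s'}\big)\big(\varphi^\alpha_{-s'}\psi\big)\in\calN\,.
$$
Thus
\begin{equation}\label{eq: sum}
I_\alpha(\phi)+I_\alpha(\psi)\subset I_\alpha(\phi\psi)\,,
\end{equation}
which gives the triangle inequality. The second part of (ii) follows from conjugation invariance of $\calN$ and the identity $\psi^{-1}\varphi^\alpha_s\psi=\varphi_s^{\psi^*\alpha}$.

Property (iii) follows from \eqref{eq: lower}, because the relation $\le$ is bi-invariant.

For (iv), put $s_0=c_\alpha(\phi)$ and suppose that $\varphi^\alpha_{-s_0}\phi$ is not on the discriminant. The discriminant is closed, so the same holds for $\varphi^\alpha_{-s}\phi$ for all $s$ in an open interval around $s_0$. This interval meets $I_\alpha(\phi)$, and by (N3) it is contained in $I_\alpha(\phi)$. This contradicts the definition of $s_0$.
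\end{proof}

\subsection*{Definition and properties of the index}

Suppose now that $V$ is a prequantization of a manifold that is not uniruled. By Example \ref{ex: bundle}, the above discussion applies. We define the \emph{non-linear Maslov index} by
$$
\mu(\phi)=\min\big(I_{\alpha_0}(\phi)\cap\Z\big)=\min\{\,l\in\Z\mid R^{-l}\phi\in\calN\,\}\,.
$$
The element $R$ lies in the kernel of $\wt G\to G$, and so it is central. It follows from the definition that
\begin{equation}\label{eq: shift}
\mu(R^l\phi)=l+\mu(\phi)\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Since $I_{\alpha_0}(\id)=[0,\infty)$ we have $\mu(\id)=0$, and so $\mu(R^l)=l$ by \eqref{eq: shift}.

The triangle inequality follows from \eqref{eq: sum}. Conjugation invariance follows from (N2), because $R$ is central.

Monotonicity follows from \eqref{eq: lower}. If $\phi$ is positive then $0\notin I_{\alpha_0}(\phi)$ by \eqref{eq: no positive}, and so $\mu(\phi)>0$.

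Finally, let $\{\phi_s\}$ be a smooth path that avoids the discriminant. For each $l\in\Z$ the path $\{R^{-l}\phi_s\}$ has the same image in $G$, so it also avoids the discriminant. By (N3), whether $R^{-l}\phi_s$ belongs to $\calN$ does not depend on $s$. Hence $\mu(\phi_s)$ is constant.
\end{proof}

\section{Applications}\label{sec: applications}

We first justify the list of examples given in the introduction. We then prove Corollary \ref{cor: main}, by the arguments that are used for lens spaces in \cite{GKPS}, and Corollary \ref{cor: links}.

\subsection*{Manifolds that are not uniruled}

If a projective manifold is not covered by rational curves then a very general point lies on none of them. So the integrable complex structure shows that it is not uniruled in our sense.

For a generic compatible $J_M$ on an arbitrary $M$, the simple spheres in a class $A$ with one marked point form a manifold of dimension $\dim M+2c_1(A)-4$ \cite[Chapter 3]{MS}. The spheres in all classes with $c_1(A)\le1$ therefore sweep out a set of measure zero. Hence, if $M$ is uniruled, then for generic $J_M$ it contains a simple $J_M$-holomorphic sphere with $c_1\ge2$. This is impossible if $c_1=-\tau[\omega_M]$ with $\tau\ge0$. In dimension four it forces $M$ to be a rational or ruled surface, possibly blown up, by a theorem of McDuff \cite{McDuff} (see also \cite[Chapter 7]{Wendl}).

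\subsection*{Orderability}

Corollary \ref{cor: main}(i) is contained in Theorem \ref{thm: selectors}. In terms of the index, a positive contractible loop would give $0=\mu(\id)>0$.

\subsection*{Unboundedness of the discriminant and oscillation metrics}

A contact isotopy $\{\phi_t\}$ is \emph{embedded} if $\phi_t\phi_{t'}^{-1}$ has no discriminant points whenever $t\ne t'$. The discriminant norm of $\phi\in\wt G$ is the least number of embedded pieces in a representative of $\phi$. For the oscillation norm one uses representatives whose pieces are embedded and either non-negative or non-positive. This norm is at least the least number of non-negative pieces in such a representative \cite{CS}.

Let $\{\phi_t\}_{t\in[0,1]}$ be embedded, with $\phi_0=\id$. For small $\epsilon>0$ we have $\phi_\epsilon\le R$, and the path $\{\phi_t\}_{t\in[\epsilon,1]}$ avoids the discriminant. By Theorem \ref{thm: main},
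$$
\mu(\phi_1)=\mu(\phi_\epsilon)\le\mu(R)=1\,.
$$
If the isotopy is non-positive then moreover $\mu(\phi_1)\le0$. By the triangle inequality, $\mu$ is a lower bound for both norms. In particular, both norms of $R^l$ are at least $l$. This proves Corollary \ref{cor: main}(ii).

\subsection*{Translated points}

Let $\alpha$ be any contact form on the prequantization $V$, and let $\phi\in\wt G$. The contact Hamiltonian of the Reeb flow of $\alpha$ with respect to $\alpha_0$ is bounded below by some $\epsilon>0$. So, for $s\ge0$,
$$
\varphi^\alpha_s\ge R^{\lfloor\epsilon s\rfloor}\qquad\text{and}\qquad\varphi^\alpha_{-s}\le R^{-\lfloor\epsilon s\rfloor}\,.
$$
By monotonicity and \eqref{eq: shift}, $\mu(\varphi^\alpha_{-s}\phi)$ tends to $\mp\infty$ as $s\to\pm\infty$. By Theorem \ref{thm: main}(iii), the path $s\mapsto\varphi^\alpha_{-s}\phi$ must then meet the discriminant on every half-line. This proves Corollary \ref{cor: main}(iii).

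\subsection*{Links of singularities and Liouville cobordisms}

Corollary \ref{cor: links}(i) follows from Example \ref{ex: bundle}. For the other two parts we use the integrated maximum principle (cf.\ \cite[Lemma 7.2]{AS}) in the following form.

\begin{lemma}\label{lem: max}
Let $W_0\subset\wh W$ be a compact domain. Assume that $\omega=d\lambda$ on a neighbourhood of the closure of $\wh W\smallsetminus W_0$. Assume also that $\lambda=-df\circ J$ near $\del W_0$, where $f$ is a defining function of $\del W_0$ that increases outwards. Then every non-constant $J$-holomorphic sphere is contained in $W_0$.
\end{lemma}

\begin{proof}
By exactness, a non-constant sphere $u$ meets $W_0$. Suppose that it is not contained in $W_0$. Take a small regular value $\delta>0$ of $f\circ u$, and let $S$ be the part of the sphere that is mapped outside the domain bounded by $\{f=\delta\}$. The area of $S$ is positive, and it equals $\int_{\del S}u^*\lambda=-\int_{\del S}d(f\circ u)\circ j$. This integral is non-positive, because $j$ maps the positive tangent direction of $\del S$ to the inward normal, along which $f\circ u$ increases.
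\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: links}(ii) and (iii)]
Let $(Z,0)\subset\C^N$ be a normal isolated singularity with a non-uniruled exceptional divisor. By Hironaka's theorem we can choose a resolution $q\colon\wt Z\to Z$ that is the blow-up of an ideal $(f_1,\dots,f_m)$ with zero set $\{0\}$, such that the exceptional components are smooth and one of them, $D$, is not uniruled. Here we use that uniruledness is a birational property.

Let $W_0$ be the preimage of a small closed ball. Let $\omega_0$ be the standard form on $\C^N$, and let $\beta$ be a cut-off function supported in the interior of the ball and equal to $1$ near $0$. For small $\epsilon>0$ the form
$$
\omega=q^*\Big(\omega_0+\epsilon\,i\del\bar\del\big(\beta\log\textstyle\sum_l|f_l|^2\big)\Big)
$$
extends over the exceptional set to a K\"ahler form on $W_0$. Indeed, near that set it is induced by the embedding of $\wt Z$ in $\C^N\times\mathbb{CP}^{m-1}$. Near $\del W_0$ we have $\omega=d\lambda$ with $\lambda=-d(|z|^2/4)\circ J$. So $W_0$ is a strong filling of the link.

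Keep the integrable structure on a neighbourhood of $W_0$, extend it to a compatible structure that is cylindrical far out in the completion, and enlarge the filling accordingly. By Lemma \ref{lem: max}, non-constant holomorphic spheres lie in $W_0$. As $\C^N$ contains no compact curves, they lie in the exceptional set. A very general point $x\in D$ lies on no other exceptional component and on no rational curve of $D$. Hence condition (a) of Definition \ref{def: divisor} holds, and condition (b) holds by Example \ref{ex: integrable}. This proves (ii).

For (iii), let $W_0$ be the filling just constructed, or the disc bundle of Example \ref{ex: bundle}. In the second case $\lambda=(1+\varrho)\alpha_0=-d\varrho\circ J$ near the boundary. Attach to $W_0$ a piece of symplectization and then the given Liouville cobordism, suitably rescaled. Extend $J$ from a neighbourhood of $W_0$ to a cylindrical structure on the completion. By Lemma \ref{lem: max} there is still no non-constant sphere through $x$, and the roots along $D$ are unaffected. So $D$ is a non-uniruled divisor of the new filling, and Theorem \ref{thm: selectors} applies.
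\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M. Abouzaid and P. Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem{ACW} D. Abramovich, C. Cadman and J. Wise, \emph{Relative and orbifold Gromov--Witten invariants}, Algebr. Geom. 4 (2017).

\bibitem{AFM} P. Albers, U. Fuchs and W. Merry, \emph{Orderability and the Weinstein conjecture}, Compos. Math. 151 (2015).

\bibitem{AK} P. Albers and J. Kang, \emph{Rabinowitz Floer homology of negative line bundles and Floer Gysin sequence}, Adv. Math. 431 (2023).

\bibitem{AA} S. Allais and P.-A. Arlove, \emph{Spectral selectors and contact orderability}, Commun. Contemp. Math. 28 (2026).

\bibitem{BKK} J. Bae, J. Kang and S. Kim, \emph{Rabinowitz Floer homology for prequantization bundles and Floer Gysin sequence}, Math. Ann. (2024), arXiv:2311.17866.

\bibitem{BZ} M. S. Borman and F. Zapolsky, \emph{Quasimorphisms on contactomorphism groups and contact rigidity}, Geom. Topol. 19 (2015).

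\bibitem{Cadman} C. Cadman, \emph{Using stacks to impose tangency conditions on curves}, Amer. J. Math. 129 (2007).

\bibitem{Cant} D. Cant, \emph{Contactomorphisms of the sphere without translated points}, J. Symplectic Geom. (2024), arXiv:2210.11002.

\bibitem{CHK} D. Cant, J. Hedicke and E. Kilgore, \emph{Extensible positive loops and vanishing of symplectic cohomology}, preprint (2023).

\bibitem{CKZ} D. Cant, E. Kilgore and J. Zhang, \emph{Equivariant Floer cohomology for contactomorphisms of quotient spaces}, arXiv:2602.21152.

\bibitem{CR} W. Chen and Y. Ruan, \emph{Orbifold Gromov--Witten theory}, in: Orbifolds in mathematics and physics, Contemp. Math. 310, Amer. Math. Soc., 2002.

\bibitem{CS} V. Colin and S. Sandon, \emph{The discriminant and oscillation lengths for contact and Legendrian isotopies}, J. Eur. Math. Soc. 17 (2015).

\bibitem{CE} J. Conway and J. Etnyre, \emph{Contact surgery and symplectic caps}, Bull. Lond. Math. Soc. 52 (2020).

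\bibitem{EKP} Y. Eliashberg, S. S. Kim and L. Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006).

\bibitem{EP} Y. Eliashberg and L. Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. 10 (2000).

\bibitem{Entov} M. Entov, \emph{K-area, Hofer metric and geometry of conjugacy classes in Lie groups}, Invent. Math. 146 (2001).

\bibitem{EH} J. Etnyre and K. Honda, \emph{On symplectic cobordisms}, Math. Ann. 323 (2002).

\bibitem{FO} K. Fukaya and K. Ono, \emph{Arnold conjecture and Gromov--Witten invariant}, Topology 38 (1999).

\bibitem{Givental} A. Givental, \emph{Nonlinear generalization of the Maslov index}, in: Theory of singularities and its applications, Adv. Soviet Math. 1, Amer. Math. Soc., 1990.

\bibitem{GKPS} G. Granja, Y. Karshon, M. Pabiniak and S. Sandon, \emph{Givental's non-linear Maslov index on lens spaces}, Int. Math. Res. Not. (2021).

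\bibitem{HS} J. Hedicke and E. Shelukhin, \emph{Non-orderability and the contact Hofer norm}, arXiv:2411.19887.

\bibitem{Lazarev} O. Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020).

\bibitem{LR} T.-J. Li and Y. Ruan, \emph{Uniruled symplectic divisors}, Commun. Math. Stat. 1 (2013).

\bibitem{McDuff} D. McDuff, \emph{Immersed spheres in symplectic $4$-manifolds}, Ann. Inst. Fourier 42 (1992).

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{MN} M. Meiwes and K. Naef, \emph{Translated points on hypertight contact manifolds}, J. Topol. Anal. 10 (2018).

\bibitem{Sandon} S. Sandon, \emph{A Morse estimate for translated points of contactomorphisms of spheres and projective spaces}, Geom. Dedicata 165 (2013).

\bibitem{Sikorav} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

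\bibitem{Tervil} B. Tervil, \emph{Translated points for contactomorphisms of prequantization spaces over monotone symplectic toric manifolds}, J. Symplectic Geom. (2021), arXiv:1811.09984.

\bibitem{UZ} I. Uljarevi\'c and J. Zhang, \emph{Hamiltonian perturbations in contact Floer homology}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem{Wendl} C. Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\end{thebibliography}

\end{document}
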